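\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\allowdisplaybreaks
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conj}{Conjecture}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\IQ}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
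\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\ri}{\mathrm{i}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\vol}{vol}
\title{The general linear group is uniformly amenable at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the discrete group $\GL(n,K)$ is uniformly exact for every
field $K$ of characteristic zero, with a modulus that depends only on $n$.
This confirms Ozawa's conjecture on linear groups in characteristic zero;
in positive characteristic the conjecture fails. It follows that every
convergent sequence of marked subgroups of $\GL(n,\IC)$ converges strongly,
and that the spectral radius of a random walk is upper semicontinuous for
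the Zariski topology on the representation variety. In particular, the set
of these spectral radii has a gap below every real number.
\end{abstract}
\maketitle

\section{Introduction}
A discrete group $\Ga$ is \emph{exact}, or \emph{amenable at infinity}, if
for every finite subset $F\Subset\Ga$ and $\ve>0$ there are a finite subset
$E\Subset\Ga$ and a map $\eta\colon\Ga\to\Prob E$ such that
\begin{equation}\label{eq:exact}
\|\eta^{sx}-s\eta^x\|_1\le\ve\qquad(s\in F,\ x\in\Ga).
\end{equation}
Guentner, Higson, and Weinberger (\cite{ghw}) proved that linear groups are
exact. Fix a free ultrafilter $\cU$ on $\IN$. Ozawa (\cite{oz}) calls $\Ga$
\emph{uniformly exact} if the ultrapower $\Ga^\cU$ acts amenably on
$(\ell_\infty\Ga)^\cU$. He shows that this holds precisely when $|E|$ can
be bounded in terms of $|F|$ and $\ve$ alone (Section~9 in \cite{oz}). One
can then take for $E$ a bounded power of $F\cup\{1\}\cup F^{-1}$, and the
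function that records the exponent is called a \emph{modulus of uniform
exactness}. His examples include free groups, limit groups, and fundamental
groups of closed real hyperbolic manifolds.

\begin{conj}[\cite{oz}]
Uniform exactness holds for all linear groups and for all torsion-free
hyperbolic groups.
\end{conj}

We settle the linear half of this conjecture.

\begin{thmA}\label{thmA:main}
For every $n$, the discrete groups $\GL(n,K)$, where $K$ ranges over the
fields of characteristic zero, are uniformly exact with a common modulus.
\end{thmA}

The assumption on the characteristic cannot be dropped. The group
$\SL(2,\overline{\mathbb F}_p)$ is locally finite, while its ultrapower
contains $\SL(2,\mathbb F_p(t))$ and so is not amenable. By \cite{oz}, an
amenable uniformly exact group has an amenable ultrapower. Since uniform
exactness is stable under extensions (\cite{oz}), Theorem~\ref{thmA:main}
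also covers all subgroups of Lie groups with finitely many components.

The point of Theorem~\ref{thmA:main} is that the ring generated by the
entries of $F$ is not fixed. The proof in \cite{ghw} begins by choosing
absolute values adapted to that ring. Here the entries may be, say, roots
of unity of growing order or rational numbers with more and more prime
factors, and no choice of places can be made in advance.

Let $\bF_r$ be the free group of rank $r$ and let $\lambda$ denote the left
regular representation of a discrete group.

\begin{corA}\label{corA:strong}
Let $\vp_j\colon\bF_r\to\GL(n,K_j)$ be homomorphisms, with $K_j$ of
characteristic zero, whose kernels converge to $N$ in $2^{\bF_r}$. Then
\[
\lim_j\|\lambda(\vp_j(f))\|=\|\lambda_{\bF_r/N}(f)\|\qquad(f\in\IC\bF_r).
\]
In particular, for every $n$, $r$, and $\ve>0$ there is $l$ such that any
$a_1,\dots,a_r$ in $\GL(n,\IC)$ that satisfy no nontrivial relation of
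length at most $l$ are almost Ramanujan:
\[
\Bigl\|\sum_j\bigl(\lambda(a_j)+\lambda(a_j^{-1})\bigr)\Bigr\|
\le2\sqrt{2r-1}+\ve.
\]
\end{corA}

\begin{corA}\label{corA:zariski}
Let $\mu$ be a finitely supported probability measure on $\bF_r$. For every
$t\in\IR$, the set
\[
\{\vp\in\Hom(\bF_r,\GL(n,\IC)):\|\lambda(\vp(\mu))\|\geq t\}
\]
is Zariski closed and defined over $\IQ$. Consequently, the set of all
values $\|\lambda(\vp(\mu))\|$ contains no infinite strictly increasing
sequence.
\end{corA}

For the simple random walk, the gap below the value $1$ is the uniform
non-amenability of linear groups. It is due to Breuillard
(\cite{br:gap,br:tits}) and was extended to quasi-regular representations
by Becker and Breuillard (\cite{bb}). Corollary~\ref{corA:zariski} gives a
gap below every value. Unlike their bounds, ours are not effective. One may
also compare the theorem of Fujiwara and Sela (\cite{fs}) that the growth
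rates of a hyperbolic group are well-ordered.

The proof replaces boundaries by Lyapunov exponents. A failure of uniform
exactness produces a sequence of reversible Markov chains on $\GL(n,\Qb)$
whose steps are specializations of finitely many matrix-valued functions on
a variety $V$. The Lyapunov exponents of all such sequences define a
holomorphic foliation on an open part of $V(\IC)$. Heights grow sublinearly
along reversible chains, and this forces the leaves to have positive
dimension. A volume estimate shows that a typical leaf is algebraic.
Restricting to a curve in a leaf, we lower the transcendence degree and
conclude by induction. Lyapunov exponents in holomorphic families of group
representations were studied in \cite{dd,mb}. Other borrowed ideas are
credited where they are used.

\section{Main theorem for reversible chains}
Put $G\coloneqq\GL(n,\Qb)$ and $\IK\coloneqq\Qb^\cU$. Then $\IK$ is an
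algebraically closed field containing $\Qb$, and $G^\cU=\GL(n,\IK)$. We
write $(s^{(k)})_k$ for a sequence that represents $s\in G^\cU$. Assertions
about the index $k$ are meant for $\cU$-almost all $k$.
Theorem~\ref{thmA:main} will be deduced from the following result, whose
terms are defined in the next section.

\begin{thm}\label{thm:flat}
Every flat system with labels in $\GL(n,\IK)$ is amenable.
\end{thm}

\section{Reversible chains and their amenability}
\begin{defn}
A \emph{chain} consists of a standard probability space $E$ of edges, a
measure-preserving involution $e\mapsto\bar e$, a measurable origin map $o$
from $E$ to a standard Borel space $X$, and a measurable group-valued label
$s(e)$ with $s(\bar e)=s(e)^{-1}$. We regard $x\coloneqq o(e)$,
$y\coloneqq o(\bar e)$, and $s\coloneqq s(e)$ as random variables. If the
group acts on a countable set $Y$, the \emph{defect} of a measurable map
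$\eta\colon X\to\Prob Y$ is $\IE\|\eta^x-s\eta^y\|_1$.
\end{defn}

The \emph{walk} of a chain is the stationary Markov sequence of edges
$e_1,e_2,\dots$ in which $e_{j+1}$ is drawn from $E$ conditioned on
$o(e_{j+1})=o(\bar e_j)$. We write $x_j\coloneqq o(e_{j+1})$ and
$g_m\coloneqq s(e_1)\cdots s(e_m)$. The walk is reversible. So the paths of
length $m$ are the edges of a chain with label $g_m$, called the $m$-th
\emph{power}. Also, if $s,s'$ are the labels of two edges drawn
independently given a common origin, then $(s^{-1},s')$ has the law of
$(s(e_1),s(e_2))$.

\begin{defn}
A \emph{flat system} is a sequence of chains $(E_k,X_k)_k$ with labels in
one finite symmetric set $S\Subset G^\cU$, which admit measurable
\emph{potentials} $f_k\colon X_k\to G$ such that
$f_k(y)=f_k(x)s^{(k)}$ almost surely. Its \emph{law} $\IP$ is the
$\cU$-limit of the laws on $S^\IN$ of the label sequences of the walks.

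Let $\Ga\le G^\cU$ be a countable group containing $S$ and $Y$ be a
countable $\Ga$-set. The system is \emph{$Y$-amenable} if for every $\ve>0$
there are a finite set $Y_0\Subset Y$, independent of $k$, and maps
$\eta_k\colon X_k\to\Prob Y_0$ of defect less than $\ve$. It is
\emph{amenable} if it is $\Ga$-amenable.
\end{defn}

By coset decomposition, amenability does not depend on the choice of $\Ga$.
It clearly holds when $\Ga$ is amenable. If all $s^{(k)}$ lie in a subgroup
$H\le G$, then we can make $f_k$ take values in $H$, by multiplying
$f_k(x)$ on the left by the inverse of a chosen representative of
$f_k(x)H$. Hence flatness is preserved under homomorphisms of linear
algebraic groups over $\Qb$. It is also preserved under conjugation in
$G^\cU$ and under taking powers.

\begin{lem}\label{lem:stab}
Suppose that a flat system is $Y$-amenable and that, for every $p\in Y$,
all flat systems with labels in the stabilizer $\Ga^p$ are amenable. Then
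the given system is amenable.
\end{lem}
\begin{proof}
Take $\eta\colon X_k\to\Prob Y_0$ of defect less than $\ve$. Write each
$p\in Y$ as $t_pp^*$, where $t_p\in\Ga$ and $p^*$ depends only on the orbit
of $p$. Consider the edges $(e,p)\in E_k\times Y_0$, with density
$\min\{\eta^x(p),\eta^y(s^{-1}p)\}$, origin $(x,p)$, reverse
$(\bar e,s^{-1}p)$, and label
$\tilde s\coloneqq t_p^{-1}st_{s^{-1}p}\in\Ga^{p^*}$. The map
$(x,p)\mapsto f_k(x)t_p^{(k)}$ is a potential. Splitting according to $p^*$
and normalizing the measures, we get finitely many flat systems, each of
which is amenable. So there is a map $\zeta$ from $X_k\times Y_0$ to the
probability measures on a fixed finite subset of $\Ga$, for which the
integral of $\|\zeta^{(x,p)}-\tilde s\zeta^{(y,s^{-1}p)}\|_1$ over the new
edges is less than $\ve$. Then
$x\mapsto\sum_p\eta^x(p)\,t_p\zeta^{(x,p)}$ has defect less than $2\ve$.
\end{proof}

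\begin{lem}\label{lem:limit}
For every flat system there is a single chain $(E,X)$, whose label sequence
has law $\IP$, with the following property. If there are maps
$X\to\Prob Y$ of arbitrarily small defect, then the system is $Y$-amenable.
\end{lem}
\begin{proof}
The flips and the conditional expectations onto the origin act
coordinatewise on the tracial ultraproduct of the algebras
$L^\infty(E_k)$. Take the smallest von Neumann subalgebra that is invariant
under these two maps and contains the indicators of the labels. It has
separable predual, so we may write it as $L^\infty(E)$ and its image under
the expectation as $L^\infty(X)$. The probability of a word of labels is
computed by iterating multiplication, flip, and expectation. Hence the law
is $\IP$. A map $X\to\Prob Y$ can be approximated by one that takes
finitely many finitely supported values. The corresponding finite partition
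of $X$ lifts to partitions of $X_k$, and the defects converge along $\cU$.
\end{proof}

Let $h$ denote the absolute logarithmic Weil height on affine space over
$\Qb$. We apply it to matrices as well. The next lemma uses the
forward--backward martingale decomposition in the manner of \cite{npss}.

\begin{lem}\label{lem:height}
For every flat system there is $C$ such that the $k$-th walk satisfies
$\IE\,h(g_m^{(k)})\le C\sqrt m\,\bigl(1+\sum_{s\in S}h(s^{(k)})\bigr)$ for
every $m\geq1$.
\end{lem}
\begin{proof}
First let $\vp\colon X_k\to\IR$ satisfy $|\vp(y)-\vp(x)|\le l$ and put
$a(x)\coloneqq\IE[\vp(y)-\vp(x)\mid x]$. Then
$2(\vp(x_j)-\vp(x_0))+a(x_j)-a(x_0)$ equals
\[
\sum_{i<j}\bigl(\vp(x_{i+1})-\vp(x_i)-a(x_i)\bigr)
-\sum_{i<j}\bigl(\vp(x_i)-\vp(x_{i+1})-a(x_{i+1})\bigr).
\]
The terms of the two sums are martingale differences for forward and for
backward time, respectively. Doob's inequality gives
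$\IE\max_{j\le m}|\vp(x_j)-\vp(x_0)|=O(l\sqrt m)$.

We may assume that all $s^{(k)}$ and all values of $f_k$ are defined over
one number field. Fix a place $v$ of it and put
$l_v\coloneqq\max_s\log\|s^{(k)}\|_v$. By the Iwasawa decomposition,
$f_k(x)=b_xu_x$ with $b_x$ upper triangular and $u_x$ isometric. Then
$\|b_x^{-1}b_y\|_v\le e^{l_v}$, so the functions
$\vp_i(x)\coloneqq\log|(b_x)_{ii}|_v$ have increments at most $l_v$. An
entry of $\prod_{j<m}b_{x_j}^{-1}b_{x_{j+1}}$ is a sum of at most
$(m+1)^n$ monomials. Each monomial has fewer than $n$ off-diagonal factors
and at most $n$ runs of diagonal factors, and each run telescopes. Hence
\[
\log^+\|g_m^{(k)}\|_v\le nl_v+2n\max_{i,\,j\le m}|\vp_i(x_j)-\vp_i(x_0)|
+1_{v\mid\infty}\,n\log(m+1).
\]
Take expectations and sum over $v$ with the usual weights.
\end{proof}

A flat system is \emph{cubic} if each $E_k$ is the set of oriented edges of
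a finite $3$-regular multigraph, with the uniform measure. A pair of labels
is \emph{adjacent} if it occurs on two distinct edges with the same origin.
The following lemma turns conditions that hold with high probability into
conditions that hold everywhere.

\begin{lem}\label{lem:select}
Let a flat system be given and let $(s,s')$ have the limit law of the
labels of two independent edges with a common origin. Let
$\cG=\cG^{-1}\subset S$ and a symmetric relation $\cR\subset S\times S$
satisfy
\[
\IP(s\in\cG)^3>24\,\IP((s,s')\notin\cR).
\]
Then there is a cubic flat system whose labels lie in $\cG$ and whose
adjacent pairs lie in $\cR$.
\end{lem}
\begin{proof}
We work with the $k$-th chain and let $p$ be the probability that
$s\in\cG$. Map an edge to $(f_k(x),s)\in G\times S$, where the involution
becomes $(a,s)\mapsto(as^{(k)},s^{-1})$. A \emph{star} is a triple
$(e_1,e_2,e_3)$ in $G\times S$ with a common first coordinate. It is
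\emph{admissible} if its labels lie in $\cG$ and are pairwise related by
$\cR$. Three independent edges with a common origin give a random star.
Since $G$ is countable, there is a finite set $\Sigma$ of admissible stars
such that the event ``all three labels lie in $\cG$ but the star is not in
$\Sigma$'' has probability less than $p^3/8$.

We claim that $0$ is a convex combination of the vectors
$\sum_j(\delta_{e_j}-\delta_{\bar e_j})$, $(e_1,e_2,e_3)\in\Sigma$.
Otherwise there is a real function $\psi$ with $\psi(\bar e)=-\psi(e)$ and
$\sum_j\psi(e_j)>0$ on $\Sigma$. By symmetry, the event
$\{s\in\cG,\ \psi\le0\}$ has probability at least $p/2$. By Jensen's
inequality, it occurs for all three edges of the random star with
probability at least $p^3/8$. One such star lies in $\Sigma$, a
contradiction.

The coefficients can be taken rational. Thus there is a nonempty finite
multiset of admissible stars in which every $e$ occurs as often as
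$\bar e$, and an even number of times. Take these stars as vertices and
match the occurrences of $e$ with those of $\bar e$. The first coordinate
is a potential on the resulting graph.
\end{proof}

\section{Lyapunov exponents and domination}\label{sec:lyap}
From here to the end of Section~\ref{sec:height} we work in the following
setting. Fix an embedding $\Qb\subset\IC$. Let $\cO\subset\IK$ be a
finitely generated $\Qb$-algebra that is the coordinate ring of a smooth
affine variety $V\subset\mathbb A^R$ of dimension $d\geq1$. Then
$M\coloneqq V(\IC)$ is a connected complex manifold. A \emph{system} will
mean a flat system with labels in
$\SO(n,\cO)=\{g:g^\tp g=1,\ \det g=1\}$.

Let $\rho_i$ be the $i$-th exterior power. For $g\in\SO(n,\cO)$ and
$z\in M$, put
\[
\ell_i(g,z)\coloneqq\log\|\rho_i(g(z))\|,\qquad
\gamma_i\coloneqq2\ell_i-\ell_{i-1}-\ell_{i+1}\quad(0<i<n).
\]
We often omit $z$. The function $\ell_i(g)$ is plurisubharmonic, and
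$\ell_0=\ell_n=0$. The number $e^{\gamma_i}$ is the ratio of the two
largest singular values of $\rho_i(g(z))$. Since
$\rho_i(g^{-1})=\rho_i(g)^\tp$, one has $\ell_i(g^{-1})=\ell_i(g)$ and
$\ell_i\geq\gamma_i/2\geq0$.

Let $\IP$ be the law of a system, $T$ be the shift, and $\IP_\omega$ be the
ergodic component of $\omega\in S^\IN$. Define
\[
L_i(\omega,z)\coloneqq\lim_m\frac1m\int\ell_i(g_m,z)\,d\IP_\omega.
\]
The limit decreases along the powers of $2$. So $L_i(\omega,\cdot)$ is
plurisubharmonic, and $0\le L_i\le C\log(2+\|z\|)$. By Kingman's theorem,
for each $z$ one has $\ell_i(g_m,z)/m\to L_i(\omega,z)$ almost surely.

For a cubic system, the universal covers rooted at a uniform vertex
converge in law along $\cU$ to a random rooted labelled $3$-regular tree,
and $\IP$ is the law of the simple random walk on it. Thus $g_m$ is the
product of the labels along a uniform reduced path whose length is almost
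surely $m/3+o(m)$. A uniform reduced ray from the root, taken together with
the tree, is stationary under moving the root along the ray. We denote this
shift by $T$ too. It follows that $u\coloneqq3\,\IE L_i$ is the mean growth
rate of $\ell_i$ along a uniform ray. We call $u$ the \emph{exponent}. By
subadditivity,
\begin{equation}\label{eq:upper}
u\le\IE\,\ell_i(s)\quad\text{on }M.
\end{equation}

\begin{defn}
A cubic system is \emph{$i$-dominated at $z$}, with constant $t>0$, if all
its adjacent pairs $(s,s')$ satisfy
\[
\ell_i(s^{-1}s',z)>\ell_i(s,z)+\ell_i(s',z)-t
\quad\text{and}\quad\gamma_i(s,z)>2t+5.
\]
For $J\subset M$, let $\cH(J)$ be the set of positive multiples of the
exponents $3\,\IE L_i$, for all $i$ and all cubic systems that are
$i$-dominated at every point of $J$. We write $\cH(z)$ for $\cH(\{z\})$.
\end{defn}

Domination is an open condition on $z$. The following is a form of the
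avalanche principle (\cite{gs}) with holomorphic parameters (\cite{ruelle}).

\begin{lem}\label{lem:dom}
Let a cubic system be $i$-dominated at $z_0$ with constant $t$, and put
$\rho\coloneqq\rho_i$ and $N\coloneqq\dim\rho$. On a neighborhood of every
sufficiently small closed ball $B$ about $z_0$, each ray $\omega$ with
labels $s_1,s_2,\dots$ determines holomorphic maps $\xi_\omega$ to $\IC^N$
and $\mu_\omega$ to $\IC^\times$ with
$\rho(s_1)\xi_{T\omega}=\mu_\omega\xi_\omega$. Put
$\mu_{\omega,m}\coloneqq\prod_{j<m}\mu_{T^j\omega}$. The following
estimates are uniform on that neighborhood.
\begin{enumerate}
\item $\log|\xi_\omega^\tp\xi_{\omega'}|=O(1)$ if $\omega$ and $\omega'$
leave a vertex by different edges.
\item $\ell_i(s_1\cdots s_m)$ differs by $O(1)$ from
$\log|\mu_{\omega,m}|$, and also from $\log|a^\tp\rho(s_1\cdots s_m)b|$ for
some $a,b$ in a fixed finite subset of $\Qb^N$.
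\item $\gamma_i(s_1\cdots s_m)\geq m\log2-O(1)$.
\end{enumerate}
Almost surely, $\ell_i(g_m)/m$ converges uniformly near $B$ to a
pluriharmonic function. The exponent $u=\IE\log|\mu_\omega|$ is
pluriharmonic near $B$, and
\begin{equation}\label{eq:lower}
u(z_0)\geq\IE\,\ell_i(s,z_0)-t-1>0.
\end{equation}
\end{lem}
\begin{proof}
Put $\delta\coloneqq e^{-t}$ and
$A_s\coloneqq\rho(s(z_0))/\|\rho(s(z_0))\|$. The singular value
decomposition gives unit vectors $p_s,q_s$ with
$\|A_s-p_sq_s^\tp\|<\delta^2/100$, and $q_s$ is proportional to
$p_{s^{-1}}$. For an adjacent pair one has $\|A_s^\tp A_{s'}\|>\delta$, and
so $|p_s^\tp p_{s'}|>0.98\,\delta$. Give projective space the metric
$\|v\wedge v'\|$, where $v,v'$ are unit representatives. Let $\Xi_s$ be the
closed ball of radius $\delta/10$ about $p_s$. Then
\begin{equation}\label{eq:trans}
|v^\tp v'|>\delta/2\quad\text{for adjacent $(s,s')$ and unit vectors }
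v\in\Xi_s,\ v'\in\Xi_{s'}.
\end{equation}
If $s'$ follows $s$ on a reduced path, then $(s^{-1},s')$ is adjacent. So
$\|A_sv\|\geq|q_s^\tp v|>\delta/2$ for unit vectors $v\in\Xi_{s'}$. Hence
$A_s$ maps $\Xi_{s'}$ to within $\delta/50$ of $p_s$, with Lipschitz
constant at most $1/25$. The lower bound on $\|A_sv\|$ also gives
\eqref{eq:lower}, in view of $\ell_i\geq\gamma_i/2$.

For $z$ near $z_0$, the matrix $\rho(s(z))$ still maps $\Xi_{s'}$ into
$\Xi_s$ with Lipschitz constant at most $1/2$. Represent the points of
$\Xi_s$ by the vectors whose Hermitian product with $p_s$ is $1$. Then the
representatives of $\rho(s_1\cdots s_m)p_{s_{m+1}}$ converge uniformly to a
holomorphic map $\xi_\omega$. This defines $\mu_\omega$, and
\eqref{eq:trans} gives (1). Summing a geometric series, we get
\[
\log\|\rho(s_1\cdots s_m)v\|=\log|\mu_{\omega,m}|+O(1)
\qquad(v\in\Xi_{s_{m+1}}).
\]
Each $\Xi_s$ contains a basis consisting of algebraic vectors. This gives
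the first half of (2). For the second half, take $b\in\Xi_{s_{m+1}}$ and
$a\in\Xi_s$ with $(s,s_1)$ adjacent. Applying the Lipschitz bound $2^{-m}$
to pairs of basis vectors gives (3). The remaining assertions follow from
(2), Kingman's theorem, and the normality of bounded families of
pluriharmonic functions.
\end{proof}

The next lemma is an analogue of Katok's approximation by horseshoes
(\cite{katok}).

\begin{lem}\label{lem:approx}
Let a system, compact sets $J_0\subset J\subset M$, and an infinite set
$\cM\subset\IN$ be given. Suppose that, almost surely, $\ell_i(g_m)/m$
converges in $C(J)$ to a function $l^\omega$ along $\cM\cup2\cM$. Then for
almost every $\omega$ that satisfies
$\liminf_{m\in\cM}\min_{J_0}\gamma_i(g_m)/m>0$ and for every $\ve>0$, there
is $u\in\cH(J_0)$ such that $u\le l^\omega+\ve$ on $J$ and
$u\geq l^\omega-\ve$ on $J_0$.
\end{lem}
\begin{proof}
Since $C(J)$ is separable, it suffices to consider an event of positive
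probability on which the $\liminf$ exceeds some $\kappa>3\ve$ and
$\|l^\omega-l\|<\ve$ for some fixed $l\in C(J)$. For the $m$-th power of
the system, put
\begin{align*}
\cG&\coloneqq\{g:|\ell_i(g)/m-l|<2\ve\text{ on }J,\
\gamma_i(g)>\kappa m\text{ on }J_0\},\\
\cR&\coloneqq\{(g,g'):\ell_i(g^{-1}g')>\ell_i(g)+\ell_i(g')-\ve m
\text{ on }J_0\}.
\end{align*}
The probability of $\cG$ is bounded below for large $m\in\cM$. The
probability of $\cR$ tends to $1$, because $(g^{-1},g',g^{-1}g')$ has the
law of $(g_m,g_m\circ T^m,g_{2m})$ and $l^{T\omega}=l^\omega$. For large
$m$, Lemma~\ref{lem:select} gives a cubic system that is $i$-dominated on
$J_0$ with constant $\ve m$. By \eqref{eq:upper} and \eqref{eq:lower}, its
exponent divided by $m$ has the required properties, with $5\ve$ in place
of $\ve$.
\end{proof}

\section{Rigidity of cross-ratios}
The next result will be used twice, to close up leaves and to bound heights
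from below. That length data determine cross-ratios is a familiar principle
(see, e.g., \cite{benoist}). Our trees need not have periodic paths, so we
replace these by Schmidt's tightness criterion for coboundaries
(\cite{schmidt}).

\begin{prop}\label{prop:rigid}
Let $u_0\in\cH(z_0)$ and let $B$ be a ball as in Lemma~\ref{lem:dom} for
the corresponding system. Let $D$ be a smooth vector field of type $(1,0)$
on an open subset $O$ of the interior of $B$, and let $\kappa\in\{0,1\}$.
If $D^2u=\kappa Du$ on $O$ for every $u\in\cH(B)$, then $Du_0=0$ on $O$.
\end{prop}
\begin{proof}
We may assume that $u_0$ is the exponent. In this proof, $\omega$ denotes a
uniform ray together with its rooted tree. Fix a point of $O$ and let
$\beta(v)$ be the real or the imaginary part of $D^2v-\kappa Dv$ at that
point. On pluriharmonic functions, $\beta$ is bounded with respect to the
supremum norm on $B$. Put $\vp(\omega)\coloneqq\beta(\log|\mu_\omega|)$ and
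$\vp_m\coloneqq\sum_{j<m}\vp\circ T^j$.

\emph{Step 1: the random variables $\vp_m$ are tight.}
Suppose not. After changing the sign of $\beta$ if necessary, there is
$c>0$ such that for arbitrarily large $A$ some $m$ satisfies
$\IP(\vp_m>A)\geq c$. Note that $m\to\infty$ as $A\to\infty$. The reduced
paths of length $m$ in the finite graphs are the edges of a system. Let
$\cG$ consist of the products of the first $m$ labels of the rays with
$\vp_m>A$, and their inverses. By Lemma~\ref{lem:dom}, for $g\in\cG$ one
has $\gamma_i(g)\geq m\log2-O(1)$ on $B$, and $\ell_i(g)$ is within $O(1)$
of a pluriharmonic function $v_g$ with $\beta(v_g)>A$.

Choose $r$ with $24\cdot2^{-r}<c^3$. Two independent reduced paths from a
vertex share at most $r$ edges with probability at least $1-2^{-r}$. By
Lemma~\ref{lem:dom}(2), $\ell_i$ is additive along reduced paths up to
$O(1)$. So the labels of two such paths satisfy
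$\ell_i(g^{-1}g')>\ell_i(g)+\ell_i(g')-t$ on $B$, where $t$ depends on $r$
but not on $A$. Let $\cR$ be the relation given by this inequality. For
large $A$, Lemma~\ref{lem:select} yields a cubic system whose exponent $u$
belongs to $\cH(B)$. By \eqref{eq:upper} and \eqref{eq:lower}, $u$ is
within $t+O(1)$ of a convex combination of the $v_g$ on $B$. Hence
$0=\beta(u)\geq A-\|\beta\|(t+O(1))$, which is absurd.

\emph{Step 2: $\beta$ annihilates the cross-ratios.}
Take a weak limit point of the Ces\`aro averages of the laws of
$(\omega,\vp_m(\omega))$ and disintegrate it over $\omega$ into probability
measures $\sigma_\omega$ on $\IR$. Since $\vp_{m+1}=\vp+\vp_m\circ T$, the
measure $\sigma_\omega$ is the translate of $\sigma_{T\omega}$ by
$\vp(\omega)$. So the least median $F(\omega)$ of $\sigma_\omega$ satisfies
$\vp=F-F\circ T$.

For distinct rays from the root, put
$b(\omega,\omega')\coloneqq\xi_\omega^\tp\xi_{\omega'}$. If they share
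exactly $m$ edges, then orthogonality gives
$b(T^m\omega,T^m\omega')=\mu_{\omega,m}\mu_{\omega',m}b(\omega,\omega')$.
Thus $b(\omega,\omega')$ has no zeros on $B$, and
\begin{equation}\label{eq:b}
\log|b(\omega,\omega')|=-2\log|\mu_{\omega,m}|+O(1).
\end{equation}
Moving the root across an edge applies one orthogonal matrix to
$\xi_\omega$ and $\xi_{\omega'}$, and multiplies each of them by a factor
$\mu^{\pm1}$. Since $\vp=F-F\circ T$, the quantity
\[
c(\omega,\omega')\coloneqq\beta(\log|b(\omega,\omega')|)+F(\omega)+F(\omega')
\]
is almost surely unchanged by this move. It is therefore a shift-invariant
function of the two-sided non-backtracking walk. This walk is a stationary
Markov chain whose state is a tree with a marked oriented edge. An
invariant function of such a chain depends only on the present state and
agrees on consecutive states. Any two oriented edges of a $3$-regular tree
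are linked by a sequence of consecutive pairs, taken in either order. So
$c$ depends only on the tree.

Take independent rays $\omega_0,\dots,\omega_N,\omega'_0,\dots,\omega'_N$
in one tree. For a permutation $\pi$ of $\{0,\dots,N\}$, put
\[
q_\pi\coloneqq\operatorname{sgn}(\pi)\prod_j
\frac{b(\omega_j,\omega'_{\pi(j)})}{b(\omega_j,\omega'_j)}.
\]
We have shown that $\beta(\log|q_\pi|)=0$ almost surely. Apply this at a
countable dense set of points in $O$. Almost surely, the function
$a_\pi\coloneqq Dq_\pi/q_\pi=2D\log|q_\pi|$ satisfies
$Da_\pi=\kappa a_\pi$ on $O$.

\emph{Step 3.}
The matrix $(b(\omega_j,\omega'_l))_{j,l}$ has rank at most $N$, so
$\sum_\pi q_\pi=0$. Applying $D$ repeatedly, we get
$\sum_\pi q_\pi a_\pi^j=0$ for all $j\geq0$. By polynomial interpolation,
at each $z\in O$ the numbers $q_\pi(z)$ with $a_\pi(z)=0$ add up to zero.
Since $q_{\mathrm{id}}=1$, there is $\pi\neq\mathrm{id}$ with $a_\pi(z)=0$.

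Suppose that $Du_0(z)\neq0$. By Birkhoff's theorem,
$m^{-1}D\log|\mu_{\omega,m}|(z)$ converges almost surely. The limit
$\theta$ depends only on the tree and has mean $Du_0(z)$. Choose a typical
tree with $\theta\neq0$ and distinct typical rays $\omega_0,\dots,\omega_N$
in it. For large $m$, choose typical rays $\omega'_j$ that share exactly
$m$ edges with $\omega_j$. The error in \eqref{eq:b} is a bounded
pluriharmonic function, so its derivative at $z$ is bounded. Hence
$D\log|b(\omega_j,\omega'_l)|(z)$ is $-2m\theta+o(m)$ for $j=l$, and $O(1)$
otherwise. It follows that
\[
a_\pi(z)=4m\theta\,|\{j:\pi(j)\neq j\}|+o(m)\neq0
\]
for every $\pi\neq\mathrm{id}$. This is a contradiction.
\end{proof}

\section{The Lyapunov foliation}
Let $\nu$ be the maximum over $z\in M$ of the complex dimension of the span
of $\{\partial u(z):u\in\cH(z)\}$, and let $U$ be the open set where it is
attained. Near a point $z_0\in U$, choose $u_1,\dots,u_\nu\in\cH(z_0)$ with
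independent $\partial u_j$ and write $u_j=\operatorname{Re}w_j$ with $w_j$
holomorphic. By maximality, the span is generated by the $dw_j$ at all
nearby points. So the fibers of the maps $w=(w_1,\dots,w_\nu)$ define a
holomorphic foliation of $U$ of codimension $\nu$. Every $u\in\cH(z)$,
$z\in U$, is constant along the plaque near $z$. If $\nu=0$, the only leaf
is $M$.

\begin{prop}\label{prop:const}
Let $\cL$ be a leaf, $z_0\in\cL$, and $z$ be in the closure of $\cL$ in
$M$. Then every system satisfies $L_i(\omega,z)=L_i(\omega,z_0)$ almost
surely for all $i$. In particular, every exponent is constant on
$\overline\cL$.
\end{prop}
\begin{proof}
We first show that $L_i(\omega,\cdot)$ is almost surely constant on any
holomorphic disc in $\cL$. On the disc, the subharmonic functions
$\ell_i(g_m)/m$ are locally uniformly bounded. Almost surely they converge
to $L_i(\omega,\cdot)$ almost everywhere, and hence in
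$W^{1,1}_{\mathrm{loc}}$ (see Section~3.2 in \cite{hormander}). Their local
$W^{1,1}$-norms are uniformly bounded, so they also converge in the mean
over $\omega$. Fix a closed square in the disc. Choose $\cM$ so that the
mean errors on the square are summable along $\cM\cup2\cM$. Then for almost
every horizontal segment $J$, almost surely, the convergence holds in
$W^{1,1}(J)$ along $\cM\cup2\cM$. In particular it is uniform on $J$, and
the limits $l_i$ are absolutely continuous.

Apply Lemma~\ref{lem:approx} to each rational subsegment $J_0\subset J$.
The functions in $\cH(J_0)$ are constant on $J_0$. So, almost surely, $l_i$
is locally constant on the set $\{2l_i-l_{i-1}-l_{i+1}>0\}$. At almost
every point of $J$ and for each $0<i<n$, we therefore have $l_i'=0$ or
$2l_i'=l_{i-1}'+l_{i+1}'$. Since $l_0=l_n=0$, all $l_i'$ vanish. The same
holds for vertical segments. Thus $L_i(\omega,\cdot)$ has zero gradient,
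and being subharmonic it is constant. This settles the case $z\in\cL$.

In general, take a sequence in $\cL$ that converges to $z$. Upper
semicontinuity gives $L_i(\omega,z)\geq L_i(\omega,z_0)$ almost surely.
Suppose that the concave sequence $(L_j(\omega,z))_j$ has a corner at $i$.
Lemma~\ref{lem:approx}, with $J_0=\{z\}$ and $J=\{z,z_0\}$, gives
$u\in\cH(z)$ such that $u(z)\geq L_i(\omega,z)-\ve$ and
$u(z_0)\le L_i(\omega,z_0)+\ve$. The function $u$ is constant on $\cL$ and
continuous at $z$. Hence $L_i(\omega,z)\le L_i(\omega,z_0)$ at all corners.
By concavity of $(L_j(\omega,z_0))_j$, this inequality holds for all $i$.
\end{proof}

\begin{lem}\label{lem:closed}
Every point $z_0\in U$ has a foliation chart whose plaques lie in distinct
leaves. In particular, the leaves are closed submanifolds of $U$.
\end{lem}
\begin{proof}
Take $u_j$ and $w$ as above, and a ball $B$ about $z_0$ as in
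Lemma~\ref{lem:dom} for all $u_j$. Take a foliation chart $O$ inside $B$
with $w(O)$ convex. If the assertion fails, there are distinct values $w^a$
and $w^a+b^a$, $a\in\IN$, that tend to $w(z_0)$ and whose plaques lie in
the same leaf. The holonomy germ from $w^a$ to $w^a+b^a$ is holomorphic,
and it preserves $\operatorname{Re}w$ by Proposition~\ref{prop:const}. So
it is the translation by $b^a$.

On $O$, every $u\in\cH(B)$ is a pluriharmonic function of $w$. It satisfies
$u(w+b^a)=u(w)$ near $w^a$ by Proposition~\ref{prop:const}, and hence
wherever both sides are defined. Let $b$ be a limit point of $b^a/\|b^a\|$
and put $D\coloneqq\sum_jb_j\,\partial/\partial w_j$. Then the holomorphic
function $Du$ has zero real part, so $D^2u=0$.
Proposition~\ref{prop:rigid} gives $b_j=2Du_j=0$ for all $j$, which
contradicts $\|b\|=1$.
\end{proof}

\begin{lem}\label{lem:boundary}
Every point $z$ in the closure of a leaf $\cL$ has a connected neighborhood
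$O$ with a proper analytic subset $Z\subset O$ such that
$O\setminus Z\subset U$ and $\cL\cap Z=\emptyset$.
\end{lem}
\begin{proof}
Take $z_0\in\cL$, and $u_j$ and $B$ as in the previous proof. Consider the
system that defines $u_j$, with its index $i$. Almost surely,
$\ell_i(g_m)/m$ converges uniformly on $J\coloneqq B\cup\{z\}$. The ratio
$\gamma_i(g_m)/m$ is eventually bounded away from zero on $B$ by
Lemma~\ref{lem:dom}, and then also at $z$ by Proposition~\ref{prop:const}.
By Lemma~\ref{lem:approx}, the limit lies almost surely in the closure of
$\cH(J)$ in $C(J)$. Taking expectations, we see that $u_j|_B$ lies in the
closed linear span of $\cH(J)|_B$.

Hence there are $v_1,\dots,v_\nu\in\cH(J)$ such that
$\partial v_1\wedge\dots\wedge\partial v_\nu$ does not vanish at $z_0$.
These functions are constant on leaves. So, by holonomy, this form vanishes
nowhere on $\cL$. It is holomorphic near $z$, and we let $Z$ be its zero
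set.
\end{proof}

We use Bishop's theorem (\cite{bishop}) in the following form. Let $Z$ be a
proper analytic subset of a connected complex manifold $O$. If a closed
analytic subset of $O\setminus Z$ of pure dimension has locally finite
volume near $Z$, then its closure in $O$ is analytic. We call a point of
$M$ \emph{generic} if it lies on no proper subvariety defined over $\Qb$.

\begin{thm}\label{thm:algebraic}
There is a leaf that contains a generic point and whose closure in $M$ is
an algebraic subvariety of dimension $d-\nu$.
\end{thm}
\begin{proof}
Take a chart $O$ as in Lemma~\ref{lem:closed} and let $W$ be the union of
the leaves that meet it. Then $w$ extends to a holomorphic submersion
$W\to w(O)$ whose fibers are leaves. By Proposition~\ref{prop:const},
$u_j=\operatorname{Re}w_j$ on all of $W$. Put
\[
\vp\coloneqq\sum_j\sqrt{1+u_j^2},\qquad\psi\coloneqq\log(1+\|z\|^2).
\]
Since $u_j\geq0$, the function $\vp$ is plurisubharmonic on $M$, and
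$0\le\vp\le C(1+\psi)$. For large $A$, the function
$\max\{\vp,2C\psi-A\}$ equals $\vp$ on any given compact set, and equals
$2C\psi-A$ outside a larger one. Stokes' formula for the Bedford--Taylor
products (\cite{bt}) therefore gives
\[
\int_M(dd^c\vp)^\nu\wedge(dd^c\psi)^{d-\nu}
\le(2C)^\nu\int_M(dd^c\psi)^d<\infty.
\]
On $W$, the form $(dd^c\vp)^\nu$ is the pullback of a positive volume form
on $w(O)$. By Fubini's theorem, almost every leaf in $W$ has finite
Fubini--Study volume. Almost every leaf also contains a generic point. Let
$\cL$ have both properties. By Lemmas~\ref{lem:closed} and
\ref{lem:boundary} and Bishop's theorem, $\overline\cL$ is analytic in $M$.
By Bishop's theorem at the hyperplane at infinity, its closure in
projective space is analytic. It is algebraic by Chow's theorem.
\end{proof}

\section{Heights and the dimension of the leaves}\label{sec:height}
The inclusion $\cO\subset\IK$ is given by points $\alpha_k\in V(\Qb)$, in
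the sense that $a^{(k)}=a(\alpha_k)$ for $a\in\cO$. Each proper subvariety
of $V$ misses $\cU$-almost all $\alpha_k$. We need two known inequalities.
Our use of the first follows Habegger (\cite{habegger}).

\emph{Siu's inequality} (Theorem~2.2.15 in \cite{lazarsfeld}). If $A$ and
$H$ are nef $\IQ$-divisors on a projective variety of dimension $d$ and
$A^d>d\,A^{d-1}H$, then $A-H$ is big.

\emph{Zhang's inequality} (\cite{zhang}; see \cite{ad,dp} for this form).
Let $Q$ be an irreducible element of $\IZ[X_0,\dots,X_d]$ that defines a
hypersurface in the torus, and let $\mathrm m(Q)$ be the mean of $\log|Q|$
over $\{|X_0|=\dots=|X_d|=1\}$. If $c<\mathrm m(Q)/((d+1)\deg Q)$, then the
algebraic points of height at most $c$ are not Zariski dense in the
hypersurface.

We also recall two elementary bounds on the Mahler measure. The sum
$\|Q\|_1$ of the moduli of the coefficients is at most
$2^{(d+1)\deg Q}e^{\mathrm m(Q)}$. For any complex polynomial, the
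coefficient at a vertex of the Newton polytope has modulus at most
$e^{\mathrm m(Q)}$.

\begin{thm}\label{thm:rank}
One has $\nu<d$.
\end{thm}
\begin{proof}
Suppose that $\nu=d$. Take $z_0\in U$, functions $u_1,\dots,u_d$ in
$\cH(z_0)$, and a small ball $B$ as in Lemma~\ref{lem:dom} on which the
$\partial u_j$ are independent. Define a vector field $D$ of type $(1,0)$
by $Du_j=u_j$. If $Du=u$ held on the interior of $B$ for all $u\in\cH(B)$,
then Proposition~\ref{prop:rigid} would give $u_1=Du_1=0$ there, contrary
to \eqref{eq:lower}. So there are $u_0\in\cH(B)$ and an interior point
$z_1$ at which the $1$-jets $(u_j,\partial u_j)$, $0\le j\le d$, form a
basis of $\IC^{d+1}$.

Apply Lemma~\ref{lem:dom} at $z_1$ to the $d+1$ systems. Each $u_j$ is a
multiple of the mean of a random pluriharmonic function $v_j$, the limit of
$\ell_i(g_m)/m$. Since the determinant is multilinear, we can choose
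typical sample paths for which the $1$-jets of $v_0,\dots,v_d$ at $z_1$ are
still a basis. Let $m$ run over the powers of $2$. By
Lemma~\ref{lem:height} and the Borel--Cantelli lemma, typical paths also
satisfy $\Lim_\cU h(g_m(\alpha_k))/(1+h(\alpha_k))=o(m)$. Taking the matrix
coefficients from Lemma~\ref{lem:dom}(2), we obtain maps
$f_m=(f_{m,0},\dots,f_{m,d})\colon V\to\mathbb A^{d+1}$ with the following
properties.
\begin{enumerate}
\item[(a)] The $f_{m,j}$ are polynomials of degree $O(m)$ over a fixed
number field, over which $V$ is defined too.
\item[(b)] Near $z_1$, a branch $\psi_m$ of $m^{-1}\log f_m$ converges
uniformly to the holomorphic map $\psi$ with
$\operatorname{Re}\psi=(v_0,\dots,v_d)$ and
$x_0\coloneqq\psi(z_1)\in\IR^{d+1}$.
\item[(c)] $\Lim_\cU h(f_m(\alpha_k))/(1+h(\alpha_k))=o(m)$.
\end{enumerate}
We show that (a) and (b) contradict (c). Below, $m$ is large and $c>0$
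denotes constants independent of $m$.

The map $\psi$ has rank $d$ at $z_1$. So the closure $Z$ of $f_m(V)$ is a
hypersurface, and $V\to Z$ has finite degree, say $e$. Take a normal
projective model of $V$ on which $f_m$ and the embedding into $\mathbb A^R$
extend to morphisms to projective spaces. Let $A$ and $H$ be the respective
pullbacks of the hyperplanes at infinity. They are nef, and $CmH-A$ is
effective by (a). Hence
\begin{equation}\label{eq:degree}
e\deg Z=A^d=O(m^d),\qquad A^{d-1}H=O(m^{d-1}).
\end{equation}

\emph{Case 1: $\Lim_\cU h(\alpha_k)=\infty$.}
Some $d$ components of $\psi$ are local coordinates at $z_1$. The image of
the same components of $\psi_m$ contains a fixed ball in $\IC^d$. This ball
has at least $cm^d$ points in each coset of $(2\pi\ri/m)\IZ^d$. So those
components of $f_m$ define a map of degree at least $cm^d$, whence
$A^d\geq cm^d$. By Siu's inequality, $A-\ve mH$ is big for a fixed rational
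$\ve>0$. Thus $h(f_m(\alpha))\geq\ve m\,h(\alpha)-O_m(1)$ outside a proper
subvariety of $V$. This contradicts (c).

\emph{Case 2: $\Lim_\cU h(\alpha_k)<\infty$.}
Let $Q$ be the irreducible integer polynomial that vanishes on $Z$. By (a)
and \eqref{eq:degree}, $\deg Q=O(m^d/e)$. For $x\in\IR^{d+1}$, let $n(x)$
be the maximum of $\langle a,x\rangle$ over the exponents $a$ of $Q$. For
$\theta\in[0,2\pi]^{d+1}$, consider the entire function
\[
F(\zeta)\coloneqq e^{-m\zeta n(x)}\,Q\bigl(\exp(m\zeta x+\ri\theta)\bigr).
\]
It is bounded by $\|Q\|_1$ on $\operatorname{Re}\zeta\geq0$. The vertex
coefficients of $Q$ are nonzero integers, so the mean of $\log|F(1)|$ over
$\theta$ is non-negative.

Let $Z'\subset Z$ be a proper subvariety outside which the fibers of $f_m$
have at most $e$ points. It has real codimension at least $4$ in the torus.
The map $(x,\theta,\zeta)\mapsto\exp(m\zeta x+\ri\theta)$ is a submersion
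for $\operatorname{Re}\zeta>0$. So for almost every $(x,\theta)$, the image
of this half-plane misses $Z'$. Choose such a pair, with $x$ close to $x_0$
and $|F(1)|\geq1$.

The independence of the $1$-jets says that
$(z,\zeta)\mapsto\psi(z)-\zeta x_0$ is a local biholomorphism at $(z_1,1)$,
where it takes the value $0$. Hence $\psi_m(z)-\zeta x$ takes every value
in a fixed ball about $0$, with $z$ near $z_1$ and $|\zeta-1|<1/2$. That
ball contains at least $cm^{d+1}$ points of
$\ri(\theta+2\pi\IZ^{d+1})/m$. They give distinct solutions $(z,\zeta)$ of
$f_m(z)=\exp(m\zeta x+\ri\theta)$. Therefore $F$ has at least
$cm^{d+1}/e$ zeros in $|\zeta-1|<1/2$. The Blaschke factor of the right
half-plane at such a zero has modulus at most $1/3$ at the point $1$. It
follows that
\[
\log\|Q\|_1\geq cm^{d+1}/e\geq cm\deg Q,
\]
and so $\mathrm m(Q)\geq cm\deg Q$. Zhang's inequality gives
$\Lim_\cU h(f_m(\alpha_k))\geq cm$. This again contradicts (c).
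\end{proof}

\section{Chains over Laurent series fields}
Let $F$ be a countable field and equip $F(\!(q)\!)$ with the absolute value
$e^{-\operatorname{ord}}$. Let $\Lat$ be the countable set of
$F[\![q]\!]$-lattices in $F(\!(q)\!)^n$, and $\La_0$ be the standard one.
Put $\vol(g\La_0)\coloneqq|\det g|$. The following is a version of
Furstenberg's criterion (\cite{furstenberg}) for reversible chains over a
field that need not be locally compact.

\begin{prop}\label{prop:lattice}
Suppose that a chain has bounded labels in $\GL(n,F(\!(q)\!))$ and that
$\lim_m m^{-1}\IE\log\|g_m\|\le0$. Then there are maps $X\to\Prob\Lat$ of
arbitrarily small defect.
\end{prop}
\begin{proof}
We use induction on $n$. Call $X_0\subset X$ \emph{invariant} if
$x\in X_0\Leftrightarrow y\in X_0$ almost surely. The antisymmetric
function $\log|\det s|$ has integral zero over every invariant set. So the
limit in the hypothesis is zero on every invariant set, and we may treat
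invariant pieces separately.

For an ultrametric seminorm $p$ on $F(\!(q)\!)^n$, let $p(\La)$ be its
maximum on $\La$. The seminorms with $p(\La_0)=1$ form a compact metrizable
space, on which $s$ acts by $sp\coloneqq p(s^{-1}\cdot)/p(s^{-1}\La_0)$.
Take a limit point of the Ces\`aro averages of the laws of
$(x_0,\|g_m^{-1}\cdot\|/\|g_m^{-1}\|)$ and disintegrate it into measures
$\sigma_x$. The Markov property and telescoping give
\begin{equation}\label{eq:stationary}
\sigma_x=\IE[s\sigma_y\mid x],\qquad
\IE\int\log p(s^{-1}\La_0)\,d\sigma_y(p)=0.
\end{equation}
These identities hold on every invariant piece as well.

For a subspace $W$, put $a_x(W)\coloneqq\sigma_x\{p:p|_W=0\}$. Let $r<n$ be
the largest integer such that, with positive probability, $a_x(W)>0$ for
some $W$ of dimension $r$. Restrict $a_x$ to the subspaces of this
dimension. The corresponding events are almost disjoint by maximality, so
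$\sum_Wa_x(W)\le1$. The support of $a_x$ can be enumerated measurably by
the Lusin--Novikov theorem. By \eqref{eq:stationary}, one has
$\IE\|a_x\|_2^2=\IE\langle a_x,sa_y\rangle$. Hence $a_x=sa_y$ almost
surely, and $\{x:a_x\neq0\}$ is invariant. Repeating this on the
complement, we are reduced to the following two cases.

\emph{Case 1: $r>0$ and $a_x\neq0$ almost surely.}
Pass to the chain with edges $(e,W)$, origin $(x,W)$, and reverse
$(\bar e,s^{-1}W)$, where $W$ has law $a_x/\|a_x\|_1$. Its label sequence
has the same law. It suffices to treat this chain, since we can average
over $W$ afterwards. After a measurable change of frame in
$\GL(n,F[\![q]\!])$ depending on $W$, the labels have the form
$\bigl(\begin{smallmatrix}s'&b\\0&s''\end{smallmatrix}\bigr)$. The
induction hypothesis gives maps $\eta'$ and $\eta''$ of defect less than
$\ve$ for $s'$ and $s''$. Push $\eta'\otimes\eta''$ forward by
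$(\La',\La'')\mapsto q^{-l}\La'\oplus\La''$. The block $b$ does not affect
the image of this lattice once $b\La''\subset q^{-l}s'\La'$. So the defect
is less than $3\ve$ for large $l$.

\emph{Case 2: $r=0$.}
The maximum of $n$ independent samples from $\sigma_x$ is then almost
surely a norm, and hence is equivalent to the standard one. So there is
$\delta_x\in(0,1)$ such that $\sigma_x\{p:p(v)<\delta_x\}\le1/(2n)$ for all
unit vectors $v$. Define the homothety-invariant function
\[
\Phi_x(\La)\coloneqq\int\log p(\La)\,d\sigma_x(p)-\frac1n\log\vol\La.
\]
Each $\La$ has a basis $(q^{-r_j}v_j)_j$, where $(v_j)_j$ is a basis of
$\La_0$ and $r_1\geq\dots\geq r_n$. Put $|\La|\coloneqq r_1-r_n$. One
always has $p(\La)\geq e^{r_n}$, and $p(\La)\geq\delta_xe^{r_1}$ with
probability at least $1-1/(2n)$. Therefore
\begin{equation}\label{eq:proper}
\Phi_x(\La)\geq|\La|/(2n)+\log\delta_x.
\end{equation}
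By \eqref{eq:stationary}, one has
$\Phi_x(\La)=\IE[\Phi_y(s^{-1}\La)\mid x]+c(x)$ for a bounded function $c$
of mean zero that does not depend on $\La$.

The function $I(x)\coloneqq\inf\Phi_x\le0$ need not be integrable, so we
use the bounded functions $I_l(x)\coloneqq\inf\{\Phi_x(\La):|\La|\le l\}$.
Choose an integer $C$ such that $|s^{-1}\La|\le|\La|+C$ always holds.
Truncating the $r_j$ shows that $0\le I_l-I_{l+C}\le C$. By
\eqref{eq:proper}, $I_l(x)=I(x)$ for large $l$. The function
$I_l(x)-\IE[I_{l+C}(y)\mid x]-c(x)$ is non-negative, and its mean
$\IE(I_l-I_{l+C})$ tends to zero. By Fatou's lemma,
$I(x)=\IE[I(y)\mid x]+c(x)$. Thus $\Psi_x\coloneqq\Phi_x-I(x)\geq0$
satisfies
\begin{equation}\label{eq:harmonic}
\Psi_x(\La)=\IE[\Psi_y(s^{-1}\La)\mid x].
\end{equation}

For $j\in\IZ$ and $\delta>0$, consider the sum of all lattices $\La$ with
$\log\vol\La=j$ and $\Psi_x(\La)<\delta$. By \eqref{eq:proper}, it is
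either zero or a lattice of volume at least $e^j$. So it stabilizes to some
$\La_x(j)$ as $\delta\downarrow0$. The set of $j$ with $\La_x(j)\neq0$ is
nonempty and $n$-periodic. For such $j$ and every large $a$, Nakayama's
lemma writes $\La_x(j)$ as a sum of $n$ lattices of volume $e^j$ with
$\Psi_x<2^{-a}$. By \eqref{eq:harmonic}, the values $\Psi_y(s^{-1}\La)$ at
these lattices are almost surely summable over $a$. Hence
$\La_x(j)\subset s\La_y(j-\log|\det s|)$, and reversing the edge gives
equality. Let $\eta^x$ be the law of $\La_x(j)$, where $j$ is uniform among
the integers in $[1,nl]$ with $\La_x(j)\neq0$. Its defect is $O(1/l)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:flat}}
\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $S$ be the set of labels and $\Ga\coloneqq\langle S\rangle$. Let
$K\subset\IK$ be the field generated over $\Qb$ by the entries of $S$. We
use induction on its transcendence degree $d$, for all $n$ at once. If
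$d=0$, then $\Ga\le G$ and $s^{(k)}=s$, and we may assume that $f_k$ takes
values in $\Ga$. By \cite{ghw}, there is $\eta$ as in \eqref{eq:exact} with
$F=S$. The map $x\mapsto\eta^{f_k(x)^{-1}}$ has defect at most $\ve$.

Let $d\geq1$. The group $\GL(n)$ embeds into $\SO(2n)$ over $\Qb$. After
changing $n$ and localizing the ring of entries, we may assume the setting
of Section~\ref{sec:lyap}, with $K$ the fraction field of $\cO$. By
Theorems~\ref{thm:algebraic} and \ref{thm:rank} and
Proposition~\ref{prop:const}, there is an irreducible algebraic curve in
$M$ that passes through a generic point and on which all exponents are
constant. Let $F\subset\IC$ be a countable algebraically closed field of
definition of this curve, and let $C$ be its smooth projective model over
$F$. Because of the generic point, restriction of functions embeds $K$ into
$F(C)$.

We claim that $m^{-1}\IE\log\|g_m\|_w\to0$ for every $w\in C(F)$. Let $q$
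be a local parameter at $w$, so that the completion of $F(C)$ is
$F(\!(q)\!)$. Define $\ell_i(g,w)$, $\gamma_i(g,w)$, and $L_i(\omega,w)$
with the norm at $w$. As $z\to w$ in $C(\IC)$, one has
\begin{equation}\label{eq:degenerate}
\ell_i(g,z)=\tau\,\ell_i(g,w)+O_g(1),\qquad\tau\coloneqq-\log|q(z)|.
\end{equation}
Suppose that the claim fails. Since $L_0=L_n=0$, there are $i$ and
$\kappa>0$ such that $\lim_m\gamma_i(g_m,w)/m>\kappa$ with positive
probability. By Kingman's theorem, Lemma~\ref{lem:select} applies to the
$m$-th power for some large $m$. It yields a cubic system all of whose
adjacent pairs satisfy
\[
\gamma_i(g,w)>\kappa m,\qquad
\ell_i(g^{-1}g',w)>\ell_i(g,w)+\ell_i(g',w)-\kappa m/3.
\]
By \eqref{eq:degenerate}, this system is $i$-dominated at all $z\neq w$
near $w$, with constant $\kappa m\tau/3$. By \eqref{eq:lower} and
$\ell_i\geq\gamma_i/2$, its exponent at $z$ is at least
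$\kappa m\tau/6-O(1)$. But the exponent is constant on the curve. This
proves the claim.

Let $\Sigma\subset C(F)$ be the finite set of poles of the entries of $S$,
and let $Y$ be the product over $w\in\Sigma$ of the sets of lattices at
$w$. Apply Proposition~\ref{prop:lattice} at each $w\in\Sigma$ to the chain
of Lemma~\ref{lem:limit}, and take product measures. This shows that the
given system is $Y$-amenable.

Let $\Delta\le\Ga$ be the stabilizer of a point of $Y$. It fixes a lattice
at every point of $C$, so its traces have no poles. They therefore lie in
$K'\coloneqq K\cap F$, where the intersection is taken in $F(C)$. As $F$ is
algebraically closed and $K\not\subset F$, the field $K'$ has transcendence
degree less than $d$. Now view $K'$ as a subfield of $\IK$. The eigenvalues
of the elements of $\Delta$ lie in its algebraic closure $\overline{K'}$.
By Burnside's theorem, every irreducible constituent of the action of
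$\Delta$ on $\IK^n$ can be realized over $\overline{K'}$. So, after
conjugation in $\GL(n,\IK)$, the group $\Delta$ is block triangular and its
block diagonal part $\pi(\Delta)$ lies in $\GL(n,\overline{K'})$.

The image under $\pi$ of a flat system with labels in $\Delta$ is flat, and
it is amenable by the induction hypothesis. Thus every flat system with
labels in $\Delta$ is $\pi(\Delta)$-amenable. Since $\ker\pi$ is nilpotent,
such a system is amenable by Lemma~\ref{lem:stab}. A second application of
Lemma~\ref{lem:stab}, to $Y$, finishes the proof.
\end{proof}

\section{Uniform exactness of linear groups}
\begin{proof}[Proof of Theorem~\ref{thmA:main}]
Suppose that $G=\GL(n,\Qb)$ is not uniformly exact. Then there are $\ve>0$
and symmetric sets $F_k\Subset G$ of bounded size, containing $1$, such
that no map $\eta\colon G\to\Prob(F_k^k)$ satisfies \eqref{eq:exact} for
$F_k$. These maps form a compact convex set, on which each
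$\|\eta^{sx}-s\eta^x\|_1$ is a continuous convex function. By compactness
and the minimax theorem, there is a finitely supported probability measure
$\mathbf m_k$ on $G\times F_k$ such that
\begin{equation}\label{eq:minimax}
\int\|\eta^{sx}-s\eta^x\|_1\,d\mathbf m_k(x,s)>\ve
\quad\text{for all }\eta\colon G\to\Prob(F_k^k).
\end{equation}
The integrand is invariant under the involution
$(x,s)\mapsto(sx,s^{-1})$, so we may assume that $\mathbf m_k$ is too.
Identify $F_k$ with the finite set $S\coloneqq\prod_\cU F_k\subset G^\cU$.
Give the edge $(x,s)$ the origin $sx$ and the label $s$. This is a flat
system with potentials $x\mapsto x^{-1}$. By Theorem~\ref{thm:flat}, there
are $l$ and maps $\eta_k\colon G\to\Prob(S^l)$ of defect less than $\ve$.
Their images under $g\mapsto g^{(k)}$ take values in $\Prob(F_k^l)$. This
contradicts \eqref{eq:minimax} for $\cU$-almost all $k$.

Hence $G$ has a modulus of uniform exactness. By \cite{oz}, the class of
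groups with a given modulus is closed under subgroups, limits of marked
groups, and directed unions. Let $K$ have characteristic zero. A finitely
generated subgroup of $\GL(n,K)$ has its entries in a finitely generated
$\IQ$-subalgebra of $K$. By the Nullstellensatz, this algebra has
homomorphisms to $\Qb$ that are injective on any given finite set. So the
subgroup is a limit of marked subgroups of $G$. Therefore $\GL(n,K)$ has
the same modulus as $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA:strong}]
Ozawa (\cite{oz}) proved that the reduced norms converge along every
convergent sequence of marked groups with a common modulus. Together with
Theorem~\ref{thmA:main}, this gives the first assertion. If the second
failed, there would be a sequence of counterexamples with $N=\{1\}$. This
is impossible, since by Kesten's theorem the norm in question equals
$2\sqrt{2r-1}$ for $\bF_r$.
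\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA:zariski}]
Let $A_t$ be the set in the statement. Let $W$ be an irreducible component
of its closure for the Zariski topology over $\IQ$, and put
$N\coloneqq\bigcap_{\vp\in W}\ker\vp$. Each $g\notin N$ is killed only on a
proper closed subset of $W$, and $A_t\cap W$ is dense in $W$. So there are
$\vp_j\in A_t\cap W$ whose kernels converge to $N$. By
Corollary~\ref{corA:strong}, $\|\lambda_{\bF_r/N}(\mu)\|\geq t$. Every
$\vp\in W$ factors through $\bF_r/N$, and the reduced norm of a positive
measure does not decrease on passing to a quotient group. Hence
$W\subset A_t$, and $A_t$ is closed. A strictly increasing sequence of
values $t_j$ would give a strictly decreasing sequence of closed sets
$A_{t_j}$, which is impossible in a Noetherian space.
\end{proof}

\end{document}
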